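\documentclass[12pt]{article}
\usepackage[letterpaper,text={6.75in,9.25in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Global attractivity of diffusive N-waves and metastability in the compressible Navier--Stokes equations with small viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The one-dimensional isentropic Navier--Stokes equations are studied for localized initial data of arbitrary size, with estimates that are uniform both in time and in the viscosity $\mu\in(0,1]$. It is shown that every solution splits into two diffusive N-waves of Burgers equation, traveling at the speed of sound. The error, measured in a scale-invariant norm, decays like a power of $t$, and neither the power nor the constant depends on $\mu$. As a consequence the gas is metastable: the smaller lobe of each wave loses mass according to an explicit logarithmic law, and survives for a time that is exponentially large in $1/\mu$. The system has no Cole--Hopf transformation, and its role is taken over by a pointwise differential inequality that holds for all values of the density and velocity.
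\end{abstract}

\section{Introduction}

A localized disturbance of a gas at rest sends out two sound pulses, and there are two classical descriptions of what becomes of them. Without viscosity they form shocks and approach N-waves, which have a positive and a negative lobe of fixed masses \cite{GL,Di,Liu}. With viscosity they approach self-similar diffusion waves, which have a single sign \cite{CL,Kaw,Ze,LZ}; see \cite{LWSX} for a recent refinement. The first description was established for data of small oscillation or variation, and the second for data that are small in a sense depending on the viscosity $\mu$. For a fixed disturbance and small $\mu$, neither applies. Lighthill \cite{Lig} argued formally that each pulse then obeys Burgers equation, so that it becomes an N-wave first and feels the viscosity only much later.

For Burgers equation itself this two-stage behavior, called metastability, is well understood. Kim and Tzavaras \cite{KT} identified the long-lived states as diffusive N-waves. Beck and Wayne \cite{BW} showed that these form an attractive invariant manifold, along which solutions drift for a time $e^{\cO(1/\mu)}$. They suggested that the same picture might apply to other conservation laws, and they asked for a construction that does not rest on the Cole--Hopf transformation. Later work has treated the periodic Burgers equation \cite{MW} and a scalar model of a radiating gas \cite{RV}. The slow motion of a shock layer in a gas on a bounded interval, a different phenomenon, is studied in \cite{MS}.

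In this paper, we prove that the picture is correct for the isentropic Navier--Stokes equations, with the physical viscosity, for every adiabatic exponent $\gamma>1$, and with no smallness assumption. In the logarithmic time $\tau=\log t$, every solution approaches a pair of diffusive N-waves on the time scale $\tau=\cO(1)$. It then follows that same pair forever, through the drift on the time scale $\tau=\cO(1/\mu)$ and on to the diffusion waves. For data of this size, the results known to us are convergence to the rest state at fixed $\mu$, without a rate \cite{Kan}, the inviscid limit on bounded time intervals \cite{CP}, and eventual bounds on the Riemann invariants for $\mu=0$ \cite{Ts}.

The proof uses no uniform bound on the amplitude or the variation of the solution. Its main tool is the following observation. Take the primitive of the right-moving wave, subtract a large multiple of the primitive of the energy, and exponentiate the result at a rate of order $1/\mu$. The function so obtained is a subsolution of a continuity equation. This allows the gas to be compared with Burgers equation, with an error governed by the remaining energy, and a separate argument shows that the energy decays uniformly in $\mu$.

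We remark that several ingredients are borrowed. The effective velocity and its energy are due to Kanel' \cite{Kan}; see also \cite{BD}. The sign behind our differential inequality is a viscous relative of the one used for extremal shocks by Leger and Vasseur \cite{LV}, and Tsuge \cite{Ts} corrects Riemann invariants by the primitive of the energy. The upper comparison is a duality argument in the spirit of \cite{Ev}. To control large values we use the entropies of \cite{LPT}, the bound on their production from \cite{CP}, and determinant identities as in \cite{Ta}.

In \S\ref{S:setup} we introduce the equations, the N-waves and a comparison lemma, and we state Theorems \ref{T1}, \ref{T2} and \ref{T3}. The lemma is proved in \S\ref{S:lemma} and the theorems in \S\ref{S:T1}, \S\ref{S:T2} and \S\ref{S:T3}. Some open questions are collected in \S\ref{S:end}. An algebraic inequality needed in \S\ref{S:lemma} is checked in the appendix.

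\section{Set-up and statement of results}\label{S:setup}

\subsection{Equations and potentials}

In Lagrangian coordinates, the specific volume $v$ and the velocity $u$ satisfy
\begin{equation}\label{ns}
v_t=u_x,\qquad u_t+p(v)_x=\mu\Big(\frac{u_x}{v}\Big)_x,\qquad p(v)=\frac{v^{-\gamma}}{\gamma},
\end{equation}
where $\gamma>1$ and $0<\mu\le1$. The rest state $(v,u)=(1,0)$ has sound speed $1$. We fix initial data with $v_0>0$ and $v_0-1,\,u_0\in C_c^\infty(-R_0,R_0)$. \emph{All constants, including those in $\lesssim$ and $\cO(\cdot)$, may depend on $\gamma$ and on the data, but never on $\mu$ or on time.}

By Kanel's theorem \cite{Kan} and standard regularity theory, there is a unique global solution with $(v-1,u)\in C^1([0,\infty);H^k)$ for every $k$, and $v$ lies between positive ($\mu$-dependent) constants. We use this only to justify our calculations.

Right-moving sound is measured by
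\[
w=u-v+1,\qquad\text{with mass}\quad M=\int(u_0-v_0+1)\,dx .
\]
Left-moving sound is measured by the same quantity for the \emph{reflected solution} $(v,-u)(-x,t)$ of \eqref{ns}. The two together determine $(v,u)$, so it suffices to state results for $w$.

Set $a=(\gamma+1)/4$, $\nu=\mu/2$, and
\[
\phi=v-1,\qquad U=(\phi,u),\qquad \sigma=p(1)-p(v),\qquad N=\phi-\sigma,\qquad P=\int_1^v\sigma .
\]
Near $v=1$ we have $N=2a\phi^2+\cO(\phi^3)$ and $P=\phi^2/2+\cO(\phi^3)$. For all $v>0$,
\begin{equation}\label{elem}
\min(\phi^2,|\phi|)+\log^2v+|\phi-\log v|\lesssim P\lesssim N\lesssim(1+p)P .
\end{equation}
The effective velocity $h=u-\mu(\log v)_x$ satisfies $h_t=\sigma_x$. The energies $e_u=u^2/2+P$ and $e_h=h^2/2+P$ therefore obey
\begin{equation}\label{energy}
\begin{aligned}
\partial_te_u&=(u\sigma+\mu uu_x/v)_x-d_u,&\qquad d_u&=\mu u_x^2/v,\\
\partial_te_h&=(u\sigma)_x-d_h,& d_h&=\mu\sigma'v_x^2/v=v^{-\gamma}(u-h)^2/\mu .
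\end{aligned}
\end{equation}
With $e=e_u+e_h$, $d=d_u+d_h$ and $E(t)=\int e\,dx$, we have $E(t)+\int_0^t\!\int d=E(0)\lesssim1$.

Define potentials $H,V$ by $H_t=\sigma$ and $V_t=u$, with initial values $\int_{-\infty}^xh$ and $\int_{-\infty}^x\phi$. Then $H_x=h$ and $V_x=\phi$, and the limits of $H$ and $V$ at $x=\pm\infty$ do not depend on $t$. We put
\[
W=H-V,\qquad K(t)=1+\sup_{s\le t}\big(\|H(s)\|_\infty+\|V(s)\|_\infty\big)<\infty .
\]
The function $W$ of the reflected solution is $(H+V)(-x,t)$ up to a constant. Since $\mu(\log^2v)_x=2(u-h)\log v$, \eqref{elem} gives $\mu\log^2v\lesssim E$. Hence
\begin{equation}\label{holder}
\Big|W-\int_{-\infty}^xw\Big|=\mu|\log v|\lesssim\sqrt{\mu E},\qquad |W(x)-W(y)|\lesssim\sqrt{E\,(1+|x-y|)} .
\end{equation}
In the second bound, $E$ may be replaced by the energy between $x$ and $y$. Finally,
\begin{equation}\label{Weq}
W_t+W_x=-N-\mu(\log v)_x .
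\end{equation}
Multiplying by a bump function $\chi(x-t)\ge0$ and using $\log^2v\lesssim N$, we obtain
\begin{equation}\label{strip}
\frac12\int_0^T\!\!\int\chi(x-t)N\le\int\chi(x)\big(W(x,0)-W(x+T,T)\big)dx+C\mu^2T\int\frac{\chi'^2}{\chi}.
\end{equation}

\subsection{Invariant manifolds}

The Burgers equation associated with $w$ is $\theta_t+\theta_x+a\theta\theta_x=\nu\theta_{xx}$. For a primitive $\Psi$ of $\theta$ it reads
\begin{equation}\label{HJ}
\cR[\Psi]:=\Psi_t+\Psi_x+\frac a2\Psi_x^2-\nu\Psi_{xx}=0 .
\end{equation}
The function $\Phi=e^{-a\Psi/\mu}$ then solves $\Phi_t+\Phi_x=\nu\Phi_{xx}$, whose kernel is $G(x-t,t)$ with $G(\xi,\tau)=(2\pi\mu\tau)^{-1/2}e^{-\xi^2/(2\mu\tau)}$. In particular, \eqref{HJ} is a contraction in $L^\infty$.

The \emph{diffusive N-waves} of mass $M$ are the solutions $\theta_{M,B}=\partial_x\Psi_{M,B}$, $B\ge0$, given by
\begin{equation}\label{Nwave}
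\Phi_{M,B}=e^{-a\Psi_{M,B}/\mu}=1+\big(e^{-aM/\mu}-1\big)\int_{-\infty}^{x-t}G(\xi,t)\,d\xi+B\,G(x-t,t).
\end{equation}
In similarity variables this is the invariant manifold of \cite{BW}, and $\theta_{M,0}$ is the diffusion wave. By scaling, $g(t):=\sup_xG(x-t,t)/\Phi_{M,0}(x,t)$ equals $g(1)/\sqrt t$, and
\begin{equation}\label{dist}
\|\Psi_{M,B}(t)-\Psi_{M,B'}(t)\|_\infty=\frac\mu a\Big|\log\frac{1+Bg(t)}{1+B'g(t)}\Big| .
\end{equation}

We will need derivative bounds. Let $\Phi(\xi,\tau)=\int G(\xi-y,\tau)\,dn(y)$ for a positive measure $n$, and suppose that $\Psi=-(\mu/a)\log\Phi$ satisfies $|\Psi|\le k$ at times $\tau$ and $2\tau$, where $k\ge1$. Write $\mathbb E$ for the mean with respect to $G(\xi-y,\tau)\,dn(y)/\Phi$. Jensen's inequality gives $\exp\mathbb E[(\xi-y)^2/(4\mu\tau)]\le\sqrt2\,\Phi(\xi,2\tau)/\Phi(\xi,\tau)$. Also $a\tau\Psi_\xi=\mathbb E(\xi-y)$ and $a\tau\Psi_{\xi\xi}=1-\mathrm{Var}(y)/(\mu\tau)$. Thus
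\begin{equation}\label{grad}
\mathbb E(\xi-y)^2\lesssim k\tau,\qquad \Psi_\xi^2+\mu|\Psi_{\xi\xi}|+|\Psi_\tau|\lesssim\frac k\tau,\qquad\Psi_{\xi\xi}\le\frac1{a\tau}.
\end{equation}

The next lemma, proved in \S\ref{S:lemma}, says that the gas obeys the comparison principle of \eqref{HJ} up to explicit errors.

\begin{Lemma}\label{L:comp}
There are positive constants $L_0,\tau_*,c_0$ with the following property. Let $\Psi$ be a bounded smooth solution of \eqref{HJ} for $t_0\le t\le t_1$, with
\[
\|\Psi_x\|_\infty+\|\mu\Psi_{xx}\|_\infty^{1/2}\le m(t)\le m_*,\qquad \Psi_{xx}\le\frac1{a(t-t_0+1)} .
\]
(i) If $L\ge L_0$ and $m_*\le1/(2L^2)$, then $\inf_x(W-\Psi)(t_0)-\inf_x(W-\Psi)(t_1)$ is at most
\[
C\Big(L^2E(t_0)+\int_{t_0}^{t_1}\Big(L^2m^3+\frac{m^2}{L^2}\Big)dt+\frac{\log(t_1+2L)}L+\sqrt{E(t_1)}+m_*\Big).
\]
(ii) If $\tau_0\ge\tau_*$ and $m_*\le c_0$, then $\sup_x(W-\Psi)(t_1)-\sup_x(W-\Psi)(t_0)$ is at most
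\[
C\Big(K(t_1)\big(m_*+\tau_0^{-1/2}\big)+\int_{t_0}^{t_1}m^3dt+\sqrt{\tau_0E(t_1)}+m_*\tau_0\Big).
\]
\end{Lemma}

\subsection{Statement of main results}

The first theorem says that the length of the violent initial phase does not grow as the viscosity is turned off.

\begin{Theorem}\label{T1} \emph{{\bf (Uniform Decay)}}
There are $\alpha\in(0,1/10]$ and $C$ such that $E(t)\le C(1+t)^{-\alpha}$ for all $t\ge0$ and all $\mu\in(0,1]$.
\end{Theorem}

\begin{Theorem}\label{T2} \emph{{\bf (Global Attractivity)}}
There are $\beta>0$, $C$ and $T_0$ with the following property. For every $\mu\in(0,1]$ there is $B\ge0$ such that the diffusive N-wave $\theta=\theta_{M,B}$ satisfies
\begin{equation}\label{main}
\sup_x\Big|\int_{-\infty}^x(w-\theta)(y,t)\,dy\Big|\le Ct^{-\beta}\qquad\text{for all }t\ge1 .
\end{equation}
Moreover, with $\bar u=\theta/2$ and $\bar v=1-\theta/2$, for $T\ge T_0$ and $\sqrt T\le\ell\le T/4$,
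\begin{equation}\label{strong}
\int_T^{2T}\!\!\int_{|x-t|\le\ell}\Big(|u-\bar u|^2+\min\big(|v-\bar v|^2,|v-\bar v|\big)\Big)dx\,dt\le C\ell\,T^{-\beta}.
\end{equation}
\end{Theorem}

\begin{Remark}
The norm in \eqref{main} is invariant under the similarity scaling, and an N-wave has size of order one in it. Likewise, $\int_T^{2T}\!\int\theta^2$ is of order $\sqrt T$ for a wave with lobes of order one, and the wave has width of order $\sqrt T$. Thus \eqref{strong} is convergence in energy, averaged in time, in the region occupied by the wave. For fixed $\mu$, \eqref{main} and \eqref{dist} give convergence to the diffusion wave as $t\to\infty$.
\end{Remark}

To describe the slow motion, let
\[
\Lambda(t)=\min\Big\{-\inf_x\int_{-\infty}^xw,\ \ \sup_x\int_x^\infty w\Big\}
\]
be the mass of the smaller lobe. It is positive and constant for a two-lobed inviscid N-wave, and it vanishes for a diffusion wave.

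\begin{Theorem}\label{T3} \emph{{\bf (Metastability)}}
For every $\mu\in(0,1]$ there is a number $\Lambda_\mu\in[0,C]$ such that
\[
\Big|\Lambda(t)-\Big(\Lambda_\mu-\frac{2\mu}{\gamma+1}\log t\Big)_+\Big|\le C(\mu+t^{-\beta})\qquad\text{for all }t\ge1 .
\]
Furthermore, $\liminf_{\mu\to0}\Lambda_\mu\ge\Lambda(0)$.
\end{Theorem}

The condition $\Lambda(0)>0$ is the analogue of the assumption in \cite{BW} that both the positive and the negative mass are nonzero. When it holds and $\mu$ is small, the three theorems give the whole life of the pulse. It is within $\delta$ of a diffusive N-wave after a time that depends on $\delta$ but not on $\mu$. Its lobes then erode at the rate $2\mu/(\gamma+1)$ per unit of $\log t$, and the smaller one is exhausted at the time
\[
t=\exp\Big(\frac{(\gamma+1)\Lambda_\mu}{2\mu}+\cO(1)\Big).
\]

\section{Proof of Lemma \ref{L:comp}}\label{S:lemma}

\subsection{The lower bound}

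Let $\lambda=L^2$, and set
\[
Z=W-\lambda\int_x^\infty e_h,\qquad D=\int_x^\infty d_h,\qquad A(v)=\int_1^v\frac{\lambda\sigma(y)-1}{y}\,dy .
\]
By \eqref{energy} and $u=h+\mu v_x/v$,
\[
Z_x=h-\phi+\lambda e_h,\qquad Z_t=\sigma-h+\lambda h\sigma+\mu A(v)_x+\lambda D .
\]
For any smooth function $\Psi$, not necessarily a solution of \eqref{HJ}, put
\[
\kappa=\Psi_x,\qquad\Theta=e^{-L(Z-\Psi)/\mu},\qquad b=1+a\kappa+L\big(A(v)-\kappa/2\big).
\]
In $\Theta_t+(b\Theta)_x$, the viscous terms of $Z_t$ and $\Psi_t$ cancel against $L(A-\kappa/2)_x\Theta$. What remains is
\[
\Theta_t+(b\Theta)_x=\Theta\Big[a\kappa_x+\frac L\mu\big(\cR[\Psi]-F-\lambda D\big)\Big],
\]
where
\begin{equation}\label{F}
F=b\,(h-\phi+\lambda e_h-\kappa)+\sigma-h+\lambda h\sigma+\kappa+\frac a2\kappa^2 .
\end{equation}
The point is that $F$ is a function of the three numbers $h,v,\kappa$ alone. We show in the appendix that, if $L\ge L_0$ and $|\kappa|\le1/\lambda$, then
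\begin{equation}\label{Fbound}
F\ge-C\big(\lambda|\kappa|^3+\kappa^2/\lambda\big)\qquad\text{for all }h\in\mathbb R,\ v>0,
\end{equation}
with $C$ independent of $L$. Therefore, whenever $|\Psi_x|\le1/\lambda$,
\begin{equation}\label{CH}
\Theta_t+(b\Theta)_x\le\Theta\Big[a\Psi_{xx}+\frac L\mu\Big(\cR[\Psi]+C\lambda|\Psi_x|^3+\frac C\lambda\Psi_x^2-\lambda D\Big)\Big].
\end{equation}
This is our substitute for the Cole--Hopf transformation.

Now let $\Psi$ be as in (i), and fix $x_0$. Put $T=t_1+2L$, $\xi=x-x_0-(t-t_1)$, and
\[
z_0=\inf_x(W-\Psi)(t_0)-\lambda E(t_0),\qquad\psi(\xi)=L^{-1}\sqrt{1+\xi^2/T^2}.
\]
We apply \eqref{CH} to $\tilde\Psi=\Psi+z_0-\psi(\xi)$. Since $|\psi'|\le1/(LT)\le1/(2\lambda)$ and $0\le\psi''\le1/(LT^2)$, we have $|\tilde\Psi_x|\le1/\lambda$, $\tilde\Psi_{xx}\le\Psi_{xx}$, and $\cR[\tilde\Psi]\lesssim1/(LT)$. At time $t_0$ we have $\Theta\le e^{-|\xi|/T}$. The function $\Theta$ decays exponentially in $x$, so integration gives
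\[
\int\Theta(t_1)\,dx\le2T(1+T)\exp\Big[\frac{CL}\mu\Big(\int_{t_0}^{t_1}\Big(\lambda m^3+\frac{m^2}\lambda\Big)dt+\frac1L\Big)\Big].
\]
The same bound holds for $\Theta(x',t_1)$ at some $x'\in[x_0,x_0+1]$. Take logarithms, use $W\ge Z$ and $\psi\le2/L$ at $x'$, and pass from $x'$ to $x_0$ with \eqref{holder}. This proves (i).

\subsection{The upper bound}

Suppose that $\varrho_t+J_x=0$ and $J_t+S_x=0$, for functions that decay rapidly in $x$. Since $h-u=-\mu(\log v)_x$,
\begin{equation}\label{dual}
\frac d{dt}\int(\varrho H-JV)=\int\big(\varrho\sigma-S\phi+\mu J_x\log v\big).
\end{equation}
Fix $x_0$, and let $\xi$ be as above, $\tau=t_1+\tau_0-t$, and $\Phi=e^{-a\Psi/\mu}$. Let $\hat\Phi$ be the multiple of $G(\xi,\tau)$ for which $\int\Phi\hat\Phi\,dx=1$. This integral is constant in time because $\hat\Phi_t+\hat\Phi_x=-\nu\hat\Phi_{xx}$. Put
\[
\varrho=\Phi\hat\Phi,\qquad j=\nu(\Phi\hat\Phi_x-\Phi_x\hat\Phi),\qquad s=\nu^2(\Phi\hat\Phi_{xx}+\Phi_{xx}\hat\Phi-2\Phi_x\hat\Phi_x).
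\]
Then $\varrho_t+\varrho_x=-j_x$ and $j_t+j_x=-s_x$, so we may take $J=\varrho+j$ and $S=\varrho+2j+s$. With $\kappa=\Psi_x$ we have $j=\nu\varrho_x+a\kappa\varrho$, and hence $\frac d{dt}\int\varrho\Psi=\frac a2\int\varrho\kappa^2$. Subtracting this from \eqref{dual} gives
\begin{equation}\label{dual2}
\frac d{dt}\int\big(\varrho(W-\Psi)-jV\big)=\int\varrho\,Q,
\end{equation}
where
\[
Q=-N-2a\kappa\phi-\frac a2\kappa^2+\frac{\mu\varrho_x(\log v-\phi)-s\phi+\mu j_x\log v}{\varrho}.
\]

Let $\omega=\nu\hat\Phi_x/\hat\Phi=-\xi/(2\tau)$, $k_0=m+\tau^{-1/2}$, and $k=|\omega|+k_0$. From $\nu\Phi_x/\Phi=-a\kappa/2$ we obtain
\[
|j|+\mu|\varrho_x|\lesssim k\varrho,\qquad|s|+\mu|j_x|\lesssim k^2\varrho .
\]
Fix a small $\delta_0>0$. Where $k\le\delta_0$, \eqref{elem} shows that $Q\le-N+Ck(\sqrt N+N)$. This is negative unless $|\phi|\lesssim k$, and in that case $Q=-2a(\phi+\kappa/2)^2+\cO(k^3)$. So $Q\le Ck^3$ there. Where $k>\delta_0$ we simply use $Q\le Ck^2(\sqrt P+P)$.

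Next we estimate $\varrho$. The ratio of $\Phi$ to its value at $\xi=0$ lies between $e^{\pm am|\xi|/\mu}$, and $\int Ge^{-am|\xi|/\mu}\ge e^{-am\sqrt\tau/\mu}$ by Jensen's inequality. Therefore
\[
\varrho\le(2\pi\mu\tau)^{-1/2}\exp\Big[-\frac\tau\mu\big(2\omega^2-2am|\omega|-am\tau^{-1/2}\big)\Big],
\]
and this is at most $(\mu\tau)^{-1/2}e^{-\omega^2\tau/\mu}$ where $|\omega|\ge Ck_0$. It follows that $\int\varrho k\lesssim k_0$ and $\int\varrho k^3\lesssim k_0^3$. If $c_0$ and $1/\tau_*$ are small, it also follows that $\varrho k^2\one_{k>\delta_0}$ is $\cO(\tau^{-2})$ in both $L^2$ and $L^\infty$. Since $\int P\lesssim1$, the right side of \eqref{dual2} is at most $C(m^3+\tau^{-3/2})$.

We integrate from $t_0$ to $t_1$. At both ends, $|\int jV|\lesssim K(t_1)(m_*+\tau_0^{-1/2})$. At time $t_1$ we have $\int\varrho|\xi|\lesssim\tau_0$, so by \eqref{holder} the average $\int\varrho(W-\Psi)$ differs from $(W-\Psi)(x_0,t_1)$ by $\cO(\sqrt{\tau_0E(t_1)}+m_*\tau_0)$. This proves (ii). \hfill$\Box$

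\section{Proof of Theorem \ref{T1}}\label{S:T1}

Lemma \ref{L:comp} with $\Psi=0$, $t_0=0$ and $L=L_0$ gives
\[
-C\log(2+t)\le W\le C\sqrt{\tau_0}+CK(t)\tau_0^{-1/2},
\]
and the same holds for the reflected solution. Fixing $\tau_0$ large, we conclude that
\begin{equation}\label{Klog}
K(t)\lesssim\log(2+t).
\end{equation}
The rest of the proof has three parts. First, states far from rest carry little energy on average. Second, little energy can lie near the lines $x=\pm t$. Third, energy that is not dissipated must travel along these lines.

\subsection{States far from rest}

Let $\vartheta=(\gamma-1)/2$, $R=v^{-\vartheta}/\vartheta$ and $\bar R=1/\vartheta$, so that $R'=-\sqrt{\sigma'}$ and $\sqrt{\sigma'}R=\gamma p/\vartheta$. Let $\av{\cdot}$ be the average over $s\in[-1,1]$ with weight $(1-s^2)^{(3-\gamma)/(2\gamma-2)}$. For a smooth function $g$ with bounded second derivative, evaluated at $\xi=u+Rs$, set
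\[
\eta_g=\av g,\qquad q_g=\sqrt{\sigma'}\,\av{sg}.
\]
Integration by parts gives $\av{sg}=\frac{\vartheta R}{\vartheta+1}\av{(1-s^2)g'}$. Hence $\partial_uq_g=-\partial_v\eta_g$ and $\partial_vq_g=-\sigma'\partial_u\eta_g$. Since $|\partial_x\av{g'}|\lesssim|u_x|+\sqrt{\sigma'}|v_x|$, the pair $(\eta,q)=(\eta_g,q_g)$ satisfies
\begin{equation}\label{entropy}
\eta_t+q_x=\mu(\eta_uu_x/v)_x+\cO(d).
\end{equation}
So do the pairs $(\phi,-u)$ and $(e_u,-u\sigma)$.

\begin{Lemma}\label{L:large}
For each $\eps\in(0,1/2]$ there is $C_\eps$ such that, for all $T$,
\[
\int_0^T\!\!\int\Big((1+p)e_u\one_{|U|\ge\eps}+(u-h)^2\Big)\le\eps\int_0^TE\,dt+C_\eps K(T).
\]
\end{Lemma}

\begin{proof}
We combine four identities. For the first, let $\Delta_0=\sigma(P-u^2/2)$. By \eqref{energy},
\[
\frac d{dt}\int He_h=\int\Big(\Delta_0+\frac\sigma2(u-h)^2-Hd_h\Big),\qquad\sigma(u-h)^2=\frac{(u-h)^2-\mu d_h}\gamma .
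\]
Hence
\begin{equation}\label{D0}
\int_0^T\!\!\int\Big(\Delta_0+\frac{(u-h)^2}{2\gamma}\Big)\lesssim K(T).
\end{equation}

For $\delta\in(0,1/3]$, let $\Omega_\delta=\{|u|+R>\bar R+\delta\}$. If $g$ vanishes for $|\xi|\le\bar R+\delta$, then $\eta_g$ and $q_g$ vanish off $\Omega_\delta$, and $|\eta_g|\le C_\delta e_u$. Let $(\eta_2,q_2)$ be such a pair, and let $(\eta_1,q_1)$ be either another one or $(\phi,-u)$. Put
\[
\Delta=\eta_1q_2-\eta_2q_1,\qquad Y=\eta_2\,\partial_u\eta_1-\eta_1\,\partial_u\eta_2 .
\]
The primitive of $\eta_1$ is bounded by $C_\delta K$, so \eqref{entropy} yields
\[
\frac d{dt}\int\Big(\int_{-\infty}^x\eta_1\Big)\eta_2\,dx=\int\Big(\Delta+\mu\frac{u_x}vY\Big)dx+\cO\Big(C_\delta K\int d\Big).
\]
In each case below, $|Y|\le C_\delta(1+R^2+|\phi|)\one_{\Omega_\delta}$, and so $Y^2/v\le C_\delta(1+p)e_u$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{Di}
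\Big|\int_0^T\!\!\int\Delta\Big|\le C_\delta K(T)+C_\delta\Big(\int_0^T\!\!\int(1+p)e_u\Big)^{1/2}.
\end{equation}
Let $f_\delta$ be smooth and nondecreasing, equal to $0$ for $\xi\le\bar R+\delta$ and to $1$ for $\xi\ge\bar R+2\delta$. Let $f_1$ be the same cutoff with $1$ in place of $\delta$. We make three choices.

(1) Take $g_1=f_\delta$ and $g_2=\xi f_\delta$. Then
\[
\Delta=\frac{\gamma p}{\vartheta}\big(\av{f_\delta}\av{s^2f_\delta}-\av{sf_\delta}^2\big)\ge0 .
\]
Also $|Y|\le C_\delta(1+R)$, because $|u|\le C+R$ whenever $\av{f_\delta'}\ne0$. If $u\ge0$ and $u+R>\bar R+3\delta$, then $f_\delta=1$ for $s\ge1-\delta/(\bar R+3\delta)$, so $\Delta\ge c_\delta p$. Adding the mirror image under $u\mapsto-u$, we obtain a function $\Delta_1$ that satisfies \eqref{Di} and $\Delta_1\ge c_\delta\,p\,\one_{\Omega_{3\delta}}$.

(2) Take $(\eta_1,q_1)=(\phi,-u)$ and $g_2=\xi f_1(|\xi|)$, so that $|Y|\lesssim|\phi|$. Since $g_2$ is nondecreasing and Lipschitz, $0\le q_2\lesssim p$. Also $|\eta_2-u|\lesssim1$. The determinant $\Delta_2=\phi q_2+u\eta_2$ therefore satisfies $\Delta_2\ge\frac34u^2-C(1+p)$.

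(3) Take $g_2=\xi^{3/2}f_1(\xi)$ and $g_1(\xi)=g_2(-\xi)$. Then $Y=0$ unless $|u|\le R$, so $|Y|\lesssim R^2$. The determinant $\Delta_3$ is $\sqrt{\sigma'}$ times the double average of $(s-s')g_2(u+Rs)g_1(u+Rs')$. It is nonnegative, and $\Delta_3\gtrsim pR^2$ when $R$ is large and $|u|\le3R/4$.

We claim that, for a large constant $A_3$ independent of $\delta$,
\begin{equation}\label{coer}
\Delta_0+\Delta_2+A_3\Delta_3\ge c\,(1+p)e_u-Cp .
\end{equation}
For small $v$ we have $\Delta_0=|\sigma|(u^2/2-P)$ and $P\le R^2/4$. If $|u|\ge3R/4$, then $\Delta_0\ge|\sigma|u^2/18\gtrsim pe_u$. Otherwise $\Delta_0\ge-CpR^2$, and $A_3\Delta_3$ dominates. For the remaining $v$, the function $p$ is bounded and $\Delta_0+\Delta_2\ge\sigma_+P+u^2/4-C$. The constant is absorbed by $\sigma_+P$ when $v$ is large and is $\cO(p)$ otherwise. This proves \eqref{coer}.

Off $\Omega_{3\delta}$ we have $\Delta_2=\Delta_3=0$ and $|u|\le\Gamma+3\delta$, where $\Gamma=\bar R-R=\int_1^v\sqrt{\sigma'}$. If $v<1$ there, then $|U|\lesssim\delta$ and $|\Delta_0|\lesssim\delta e_u$. If $v\ge1$, then $u^2-\Gamma^2\le3\delta(|u|+\Gamma)$, and so
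\[
\Delta_0\ge\sigma(P-\Gamma^2/2)-C\delta e_u .
\]
Because $\sigma'$ is decreasing, $(P-\Gamma^2/2)'=\sigma-\sqrt{\sigma'}\,\Gamma>0$ for $v>1$. Moreover, $\Gamma$ is bounded and $P\to\infty$ as $v\to\infty$. If $\delta/\eps$ is small and $|U|\ge\eps$, then $\phi\gtrsim\eps$, and the first term is at least $c_\eps(1+p)e_u$.

Choosing $A_1=A_1(\delta)$ large, we conclude that for all states
\[
\Delta_0+A_1\Delta_1+\Delta_2+A_3\Delta_3\ge c_\eps(1+p)e_u\one_{|U|\ge\eps}-C\delta e_u ,
\]
with $c_\eps$ and $C$ independent of $\delta$. Now integrate and use \eqref{D0} and \eqref{Di}. Bound the square root term in \eqref{Di} by $\delta\iint(1+p)e_u+C_\delta$, and take $\delta$ much smaller than $\eps c_\eps$.
\end{proof}

Put $\cJ(t)=\int_0^tE+K(t)$. The lemma gives $\int_0^t\!\int(1+p)e_u\lesssim\cJ(t)$, and $(1+p)e_u$ dominates $|u\sigma|$, $N$ and $u^2/v$. Multiplying \eqref{energy} by a cutoff at scale $\ell\ge2R_0$, we find
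\begin{equation}\label{ext}
\int_{|x|\ge\ell}e(x,t)\,dx+\int_0^t\!\!\int_{|x|\ge\ell}d\lesssim\frac{\cJ(t)}\ell .
\end{equation}

\subsection{The energy near the sound lines}

We will find $\alpha\le1/10$ and $T_*$, independent of $\mu$, such that no $T\ge T_*$ satisfies
\begin{equation}\label{record}
E_*:=E(T)\ge T^{-\alpha},\qquad E(t)\le(T/t)^\alpha E_*\quad\text{for }0<t\le T .
\end{equation}
This proves the theorem. Indeed, the maximum of $t^\alpha E(t)$ on any interval $[0,t_1]$ is then either less than $1$ or attained before $T_*$.

So assume \eqref{record} with $T$ large. Then $\cJ(t)\lesssim t(T/t)^\alpha E_*+\log T$ for $t\le T$. We first show that, for $0<\delta\le1/4$,
\begin{equation}\label{front}
\int_0^T\!\!\int_{|x-t|\le\delta T}N\lesssim\delta^{1/2}TE_*+T^{4/5}.
\end{equation}

Let $T^{3/4}\le y\le T$, and let $I$ be $[-2y,-y]$ or $[y,2y]$. Choose a smooth convex $\psi\ge0$ that vanishes on $I$, with $y|\psi'|+y^2\psi''\lesssim T^{1/10}$, and with $\psi\ge T^{1/10}\operatorname{dist}(\cdot,I)/y$ on the far set $\{\operatorname{dist}(\cdot,I)\ge y/2\}$. Take $L=L_0$, and put
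\[
\chi=n^{-1}e^{-L\psi/\mu},\qquad n=\int e^{-L\psi/\mu}\in[y,Cy].
\]
If $I=[y,2y]$, set $z_0=M$ and $f=0$. If $I=[-2y,-y]$, set $z_0=-\lambda\int e_h(x,0)\,dx$ and $f(t)=\int_0^tD(s-y/2,s)\,ds$. In both cases, when $x-t$ is not in the far set we have $f'(t)\le D(x,t)$, and $Z=z_0$ at $t=0$.

Apply \eqref{CH} with $\Psi=z_0+\lambda f(t)-\psi(x-t)$, for which $\cR[\Psi]=\lambda f'+\frac a2\psi'^2+\nu\psi''$. By \eqref{Klog}, the far set contributes at most $\epsilon=e^{-T^{1/10}/(4\mu)}$ to $X(t)=n^{-1}\int\Theta\,dx$. Thus
\[
X(0)\le1+\epsilon,\qquad X'\le\frac C\mu\Big(\frac{T^{1/5}}{y^2}X+\epsilon f'\Big).
\]
Since $f\lesssim1$, it follows that $\mu\log X(T)\le CT^{6/5}/y^2+C\epsilon\le CT^{-3/10}$. By Jensen's inequality and $W\ge Z$,
\[
\int\chi(x)W(x+T,T)\,dx\ge z_0+\lambda f(T)-CT^{-3/10}.
\]
For the left interval, \eqref{energy} and \eqref{ext} give
\[
-\frac{z_0}\lambda-f(T)=\int e_h(T)+\int_0^T\!\!\int_{x<s-y/2}d_h\le E(y/4)+\int_0^{y/4}\!\!\int_{x<-y/4}d\lesssim\Big(\frac Ty\Big)^\alpha E_*+\frac{\log T}y .
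\]
Up to $\cO(\epsilon)$, the average $\int\chi W(x,0)\,dx$ is $0$ for the left interval and $M$ for the right one. Also $\mu^2T\int\chi'^2/\chi\lesssim T^{-3/10}$, and $\chi\gtrsim1/y$ on $I$. So in both cases \eqref{strip} yields
\[
\int_0^T\!\!\int_{x-t\in I}N\lesssim y\big((T/y)^\alpha E_*+T^{-3/10}\big).
\]
We sum this over $y=2^kT^{3/4}\le\delta T$. The core $|x-t|\le T^{3/4}$ contributes $\cO(T^{3/4}\log T)$, by \eqref{strip} and \eqref{Klog}. This proves \eqref{front}. By reflection, the same bound holds near $x=-t$.

\subsection{Transport of the energy}

Let $g$ be odd, smooth and compactly supported, and equal to $(\xi^3-3\bar R^2\av{s^2}\xi)/(6\bar R\av{s^2})$ for $|\xi|\le\bar R+1$. Then $\eta_g=-u\phi+\cO(|U|^3)$ near $U=0$. The relations between $\eta_g$ and $q_g$ give $q_g-\bar q=(u^2+\phi^2)/2+\cO(|U|^3)$, where $\bar q$ is the value at rest. The pairs
\[
\eta_\pm=\tfrac12(e_u\pm\eta_g),\qquad q_\pm=\tfrac12\big(-u\sigma\pm(q_g-\bar q)\big)
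\]
satisfy \eqref{entropy}, together with $|\eta_\pm|\lesssim e_u$ and $(\partial_u\eta_\pm)^2/v\lesssim(1+p)e_u$. With $w_\pm=(u\mp\phi)\one_{|U|<\eps}$, they also satisfy
\begin{equation}\label{pm}
|q_\pm\mp\eta_\pm|+|\eta_\pm-w_\pm^2/4|\lesssim\eps e_u+(1+p)e_u\one_{|U|\ge\eps},
\end{equation}
uniformly in $\eps$.

Let $0\le\zeta\le1$ vanish for $|x|\le\delta T/2$ and equal $1$ for $|x|\ge\delta T$, with $|\zeta'|\lesssim1/(\delta T)$. Multiply \eqref{entropy} by $\zeta(x\mp t)$, and integrate from time $\delta^2T$ to $t\in[T/2,T]$. At the initial time the weight is supported in $|x|\ge\delta T/4$. By \eqref{ext}, \eqref{pm} and Lemma \ref{L:large},
\[
\Big|\int\zeta(x\mp t)\eta_\pm dx\Big|\lesssim\frac{\cJ(\delta^2T)}{\delta T}+\big(E(\delta^2T)-E(T)\big)+\frac{\eps TE_*+C_\eps\log T+\cJ(T)^{1/2}}{\delta T}.
\]
Given $\delta$, take $\eps=\delta^{3/2}$, then $\alpha\le1/10$ so small that $\delta^{-2\alpha}\le1+\delta^{1/2}$, and then $T_*$ large. By \eqref{record}, the right side is at most $C\delta^{1/2}E_*$, with $C$ independent of $\delta$. Integrating in $t$ and using \eqref{pm} once more, we get
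\begin{equation}\label{outside}
\int_{T/2}^T\int_{|x\mp t|\ge\delta T}w_\pm^2\lesssim\delta^{1/2}TE_* .
\end{equation}

Now $e\lesssim w_+^2+w_-^2+e_u\one_{|U|\ge\eps}+(u-h)^2$ and $w_\pm^2\lesssim w_\mp^2+N$. The two strips $|x\mp t|\le\delta T$ are disjoint for $t\ge T/2$. Hence Lemma \ref{L:large}, \eqref{outside} and \eqref{front} give
\[
\frac T2E_*\le\int_{T/2}^TE\lesssim\delta^{1/2}TE_*+\sum_\pm\int_{T/2}^T\int_{|x\mp t|\le\delta T}N\lesssim\delta^{1/2}TE_*+T^{4/5}.
\]
Since $TE_*\ge T^{9/10}$, this is impossible when $\delta$ is small and $T_*$ is large. \hfill$\Box$

\section{Proof of Theorem \ref{T2}}\label{S:T2}

We first follow $W$ by a solution of \eqref{HJ} started at a late time $T$. We then replace that solution by a diffusive N-wave, and finally remove the dependence on $T$.

\subsection{Comparison with Burgers equation}

Let $T$ be large, let $\tau_1=T^\alpha$, and let $\Psi^T$ solve \eqref{HJ} with $\Psi^T(x,T-\tau_1)=W(x+\tau_1,T)$. We claim that
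\begin{equation}\label{shadow}
\|W(t)-\Psi^T(t)\|_\infty\lesssim T^{-\alpha/9}\qquad\text{for all }t\ge T .
\end{equation}
By \eqref{holder} and Theorem \ref{T1}, $|W(x-\xi,T)-W(x,T)|\le\epsilon(1+|\xi|/\sqrt{\tau_1})$ with $\epsilon\lesssim T^{-\alpha/4}$. We insert this into
\[
\Psi^T(x,T)=-\frac\mu a\log\int G(\xi,\tau_1)e^{-aW(x-\xi,T)/\mu}d\xi .
\]
For $c\ge0$ we have $\int G(\xi,\tau_1)e^{c|\xi|/\sqrt{\mu\tau_1}}d\xi\le e^{c+c^2/2}$. Using this in one direction and Jensen's inequality in the other, we find $\|\Psi^T(T)-W(T)\|_\infty\lesssim\epsilon+\epsilon^2$.

Now let $t_0=2^kT$ with $k\ge0$, and let $t_0\le t_1\le2t_0$. By \eqref{Klog} and \eqref{grad}, the hypotheses of Lemma \ref{L:comp} hold with
\[
m(t)^2=\frac{C\log t_0}{t-t_0+t_0^\alpha},\qquad L=t_0^{\alpha/8},\qquad\tau_0=t_0^{\alpha/4}.
\]
By Theorem \ref{T1} and \eqref{Klog}, every error term in the lemma is $\cO(t_0^{-\alpha/8}\log^2t_0)$. Summing over $k$ proves \eqref{shadow}.

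\subsection{Approach to the manifold of N-waves}

First, $W(x,T)$ is within $CT^{-1/2}$ of its limits $0$ and $M$ when $|x|\ge T^5$. To see this, take an interval of length $T^3$ in that region. There $W(x,T)$ differs from its limit by $\int_0^T(\sigma-u)\,dt$. Since $|\sigma|\le|\phi|+N$ and $\cJ(T)\lesssim T$, the average of this difference over the interval is $\cO(T^{-1/2})$. By \eqref{ext}, the energy in the interval is $\cO(T^{-4})$, so by \eqref{holder} the oscillation of $W$ there is $\cO(T^{-1/2})$ as well.

We may therefore replace the data of $\Psi^T$ by these limits outside a bounded interval, at a cost $\cO(T^{-1/2})$. In the variables $\xi=x-t$ and $\tau=t-T+\tau_1$, the Cole--Hopf transform of the modified solution is $\int G(\xi-y,\tau)\Phi_0(y)\,dy$. Here $\mu|\log\Phi_0|\lesssim\log T$, and with $\ell=2T^5$ we have $\Phi_0=1$ for $y<-\ell$ and $\Phi_0=e^{-aM/\mu}$ for $y>\ell$. For $0\le s\le1$, put
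\[
\pi_s(y)=y-(1-s)\max(-\ell,\min(y,\ell)),\qquad\Psi^s=-\frac\mu a\log\int G(\xi-\pi_s(y),\tau)\Phi_0(y)\,dy .
\]
Then $\Psi^1$ is the modified solution, and $\Psi^0$ is the N-wave \eqref{Nwave} of age $\tau$ with $B=\int_{-\ell}^\ell\Phi_0$.

The map $\pi_s$ is onto and $1$-Lipschitz. So the last integral lies between $\inf\Phi_0$ and $(1+2\ell/\sqrt{2\pi\mu\tau})\sup\Phi_0$, and $|\Psi^s|\lesssim\log T$ for $\tau\ge\ell^2$. Since $|\partial_s\pi_s|\le\ell$, \eqref{grad} gives
\[
|\partial_s\Psi^s|\le\frac{\ell\,\mathbb E|\xi-\pi_s(y)|}{a\tau}\lesssim\ell\sqrt{\frac{\log T}\tau}.
\]
By \eqref{grad} again, changing the age from $\tau$ to $t$ costs $\cO(t^{-1}T\log T)$. For $t\ge T^{12}$, both errors are $\cO(T^{-1/2})$.

Put $\beta=\alpha/108$ and $t_k=2^k$, and take $T=t_k^{1/12}$. We have shown that, for each $k$ beyond some $k_0$ independent of $\mu$, there is $B_k\ge0$ with
\begin{equation}\label{Bk}
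\|W(t)-\Psi_{M,B_k}(t)\|_\infty\lesssim t_k^{-\beta}\qquad\text{for all }t\ge t_k .
\end{equation}

\subsection{Selection of a single N-wave}

Let $y_k=B_kg(t_k)$. By \eqref{dist} and \eqref{Bk},
\[
\big|\log(1+y_{k+1})-\log(1+y_k/\sqrt2)\big|\le\eps_k:=Ct_k^{-\beta}/\mu .
\]
Let $n_0\ge k_0$ be the first index with $\eps_k\le1/100$. For $k\ge n_0$,
\[
|y_{k+1}-y_k/\sqrt2|\le2\eps_k(1+y_k),\qquad\text{so}\quad y_{k+1}\le0.73\,y_k+0.02 .
\]
Hence there is a first $n\ge n_0$ with $y_n\le1$, and $y_k\le1$ for all $k\ge n$. Take $B=B_n$ and $\tilde y_k=Bg(t_k)=2^{(n-k)/2}y_n$. We claim that
\[
|\log(1+y_k)-\log(1+\tilde y_k)|\lesssim\eps_k\qquad\text{for all }k\ge k_0 .
\]
For $k\ge n$, we have $|y_k-\tilde y_k|\lesssim\sum_{n\le j<k}2^{(j-k)/2}\eps_j\lesssim\eps_k$, because $\beta<1/4$. For $n_0\le j<n$, we have $y_j>1$ and hence $y_{j+1}=(1+\cO(\eps_j))y_j/\sqrt2$. This gives $|\log(y_k/\tilde y_k)|\lesssim\eps_k$ for $n_0\le k<n$. For $j<n_0$, each step changes both logarithms by at most $\eps_j+\log\sqrt2\lesssim\eps_j$, and summing from $k$ to $n_0$ covers the remaining case.

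By \eqref{dist}, \eqref{Bk} and the $L^\infty$ contraction,
\begin{equation}\label{WPsi}
\|W(t)-\Psi_{M,B}(t)\|_\infty\lesssim t^{-\beta}\qquad\text{for }t\ge t_{k_0}.
\end{equation}
In particular, $\Psi_{M,B}(t_{k_0})$ is bounded uniformly in $\mu$. By \eqref{Nwave}, so is $\Psi_{M,B}(t)$ for every $t\ge1$. Hence \eqref{WPsi} extends to all $t\ge1$, and $K(t)\lesssim1$. With \eqref{holder} and Theorem \ref{T1}, this proves \eqref{main}.

\subsection{Convergence in energy}

Let $\eps=T^{-\beta}$, and let $\chi(x-t)\ge0$ be a smooth cutoff at scale $\ell$, equal to $1$ for $|x-t|\le\ell$ and supported in $|x-t|\le2\ell$. Double integrals are taken over $T\le t\le2T$, $|x-t|\le2\ell$. Since $K\lesssim1$, \eqref{strip} gives $\iint N\lesssim\ell$.

In this region the primitive of the N-wave of the reflected solution is exponentially small, by \eqref{Nwave} and the bound $B\le e^{C/\mu}$. So by \eqref{main} and its reflection, each of $u+\phi$, $u-\bar u$ and $v-\bar v$ is the $x$-derivative of a function of size $\cO(\eps)$. By \eqref{grad}, $|\theta|\lesssim T^{-1/2}$ and $\theta_x\le C/T$. Thus, if $f$ is smooth near $0$ and $f(0)=0$, the total variation of $\chi f(\theta)$ is $\cO(\ell/T)$, and
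\begin{equation}\label{weak}
\Big|\iint\chi f(\theta)(u-\bar u)\Big|+\Big|\iint\chi f(\theta)(v-\bar v)\Big|\lesssim\eps\ell .
\end{equation}

Subtract \eqref{HJ} from \eqref{Weq} and integrate against $\chi$. Using \eqref{WPsi} and $\log v+\theta/2=v-\bar v+\cO(N)$, we get
\[
\iint\chi\Big(N-\frac a2\theta^2\Big)=\cO(\eps\ell)+\mu\iint\chi_x\big(v-\bar v+\cO(N)\big)=\cO(\eps\ell).
\]
Let $N(v|\bar v)=N(v)-N(\bar v)-N'(\bar v)(v-\bar v)$. Since $N(\bar v)=a\theta^2/2+\cO(T^{-3/2})$, \eqref{weak} gives $\iint\chi N(v|\bar v)\lesssim\eps\ell$. As $N(v|\bar v)\gtrsim\min(|v-\bar v|^2,|v-\bar v|)$, this proves the part of \eqref{strong} that concerns $v$.

For the velocity we use
\[
\frac d{dt}\int\chi Vu=\int\chi(u^2-\sigma\phi)-\int\chi_xV(u+\phi-N)-\mu\int(\chi\phi+\chi_xV)\frac{u_x}v ,
\]
integrated from $T$ to $2T$. The boundary terms and the last term are $\cO(\sqrt\ell)$, by the energy bound and $\phi^2/v\lesssim N$. After an integration by parts in $u+\phi$, the middle term is bounded by
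\[
C\eps\iint\big(|\chi_{xx}|+|\chi_x\phi|\big)+C\iint|\chi_x|N\lesssim\eps\ell .
\]
So, by \eqref{weak},
\[
\iint\chi(u-\bar u)^2=\iint\chi(\sigma\phi-\bar u^2)+\cO(\eps\ell).
\]
The function $\sigma\phi$ equals $\bar u^2+\cO(T^{-3/2})$ at $v=\bar v$, and its first-order Taylor remainder about $\bar v$ is $\cO(N(v|\bar v))$. One more use of \eqref{weak} shows that the right side is $\cO(\eps\ell)$. \hfill$\Box$

\section{Proof of Theorem \ref{T3}}\label{S:T3}

Note that $\Lambda(t)=\min(0,M)-\inf_x\int_{-\infty}^xw$. Put $\Phi_*=\max(1,e^{-aM/\mu})$. By \eqref{main},
\[
\Lambda(t)=\frac\mu a\log\frac{\sup_x\Phi_{M,B}}{\Phi_*}+\cO(t^{-\beta}).
\]
By \eqref{Nwave}, the ratio lies between $\max(1,y)$ and $1+y$, where $y=B/(\Phi_*\sqrt{2\pi\mu t})$. Since $\mu/(2a)=2\mu/(\gamma+1)$, the asserted law follows with
\[
\Lambda_\mu=\frac\mu a\Big(\log\frac B{\Phi_*\sqrt{2\pi\mu}}\Big)_+ .
\]
Taking $t=1$ shows that $\Lambda_\mu\lesssim1$.

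Finally, fix $T\ge1$, and fix a bump function $\chi$ of mass one with $\int\chi'^2/\chi<\infty$. By \eqref{strip} and \eqref{holder},
\[
\limsup_{\mu\to0}\ \inf_x\int_{-\infty}^xw(y,T)\,dy\le\int\chi(x)\int_{-\infty}^xw(y,0)\,dy\,dx .
\]
Letting $\chi$ concentrate at a minimum point of $\int_{-\infty}^xw(y,0)\,dy$, we find $\liminf_{\mu\to0}\Lambda(T)\ge\Lambda(0)$. Hence $\liminf_{\mu\to0}\Lambda_\mu\ge\Lambda(0)-CT^{-\beta}$, and $T$ is arbitrary. \hfill$\Box$

\section{Concluding remarks}\label{S:end}

The Cole--Hopf transformation has been used above only for the comparison equation. For the gas itself it was replaced by the inequality \eqref{CH}, which rests on an energy identity and on genuine nonlinearity.

The exponents $\alpha$ and $\beta$ produced by the argument are small, and we expect the true rate in Theorem \ref{T1} to be $t^{-1/2}$. We have also not shown that $\Lambda_\mu$ converges as $\mu\to0$, a question tied to the uniqueness of the inviscid limit for large data. For a heat-conducting gas, the entropy left behind by the shocks can trap sound, so the argument of \S\ref{S:T1} would need a new idea. The two-dimensional incompressible problem raised in \cite{BW} is not addressed here.

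\section{Appendix}

We prove \eqref{Fbound}. Recall that $\lambda=L^2$ and $|\kappa|\le1/\lambda$. Put
\[
y=A-\kappa/2,\qquad r=b-1=a\kappa+Ly,\qquad Y=\lambda P-\phi .
\]
By \eqref{F}, $F=\frac12b\lambda h^2+(r+\lambda\sigma)h+\sigma+bY-r\kappa+\frac a2\kappa^2$. If $b>0$, minimizing over $h$ gives
\begin{equation}\label{F0}
F\ge-N+\lambda P-\frac{\lambda\sigma^2}{2b}+r\Big(Y-\frac\sigma b-\frac r{2b\lambda}-\kappa\Big)+\frac a2\kappa^2 .
\end{equation}
We fix a large constant $S\ge2$ first, and then take $L$ large.

\emph{The case $\lambda|\phi|\ge S$.} Let $\Pi=\int_1^v\sigma(z)\,dz/z$, so that $A=\lambda\Pi-\log v$. We have $\Pi\gtrsim\phi^2$ for $|\phi|\le1/2$, $\Pi\gtrsim\log v$ for $v\ge3/2$, and $\Pi\gtrsim p$ for $v\le1/2$. So for large $S$ and $L$,
\[
A\ge\lambda\Pi/2\ge1/\lambda,\qquad r\ge LA/2\ge L\lambda\Pi/4,\qquad b\ge1 .
\]
The bracket in \eqref{F0} is at least $\lambda P-2\phi_+-\frac3{2\lambda}\ge\lambda P/2$. Therefore
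\[
F\ge\frac18L\lambda^2\Pi P-N-\lambda\Big(\frac{\sigma^2}{2b}-P\Big)_+ .
\]
It suffices to show that the last two terms are $\cO(\lambda^2\Pi P)$, for then $F\ge0$ when $L$ is large.
\begin{itemize}
\item For $|\phi|\le1/2$ they are $\cO(\phi^2+\lambda|\phi|^3)=\cO(\lambda^2\phi^4)$.
\item For $v\ge3/2$ we have $\sigma^2/2\le P$ and $N\lesssim P$.
\item For $v\le1/2$ we have $N\lesssim p$ and $\lambda\sigma^2/b\lesssim p$, while $\Pi P\gtrsim p$.
\end{itemize}

\emph{The case $\lambda|\phi|\le S$.} Put $s=\lambda\phi$ and $Y'=\lambda\sigma^2/2-\sigma$. Each of $A$, $Y$ and $Y'$ equals $-\phi(1-s/2)+\cO(\phi^2)$. In particular, $|r|\lesssim1/L$ and $b\ge1/2$. The right side of \eqref{F0} can be rewritten as
\[
-N+\lambda\Big(P-\frac{\sigma^2}2\Big)+r\Big(Y+\frac{Y'}b-\kappa\Big)-\frac{r^2}{2b\lambda}+\frac a2\kappa^2 .
\]
Since $P-\sigma^2/2=\frac43a\phi^3+\cO(\phi^4)$ and $Y'/b=Y'+\cO(|r|/\lambda)$, this equals
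\[
-2a\phi^2\Big(1-\frac{2s}3\Big)+2ry+\frac a2\kappa^2+\cO\Big(|\phi|^3+|r|\phi^2+\frac{r^2}\lambda\Big).
\]
Now $2ry+\frac a2\kappa^2=2aA^2+(2L-2a)y^2$. The error term is at most $(L/4+C)y^2+C(\phi^2+\kappa^2)/\lambda$. Hence, for large $L$,
\[
F\ge2a\phi^2\Big(\frac{s^2}4-\frac s3\Big)+Ly^2-\frac C\lambda(\phi^2+\kappa^2).
\]

If $s\ge3/2$, the first term is at least $a\phi^2/8$. It absorbs $C\phi^2/\lambda$, and so $F\ge-C\kappa^2/\lambda$.

If $s\le3/2$, then $|A|\ge|\phi|/5$, so either $|\phi|\le10|y|$ or $|\phi|\le5|\kappa|$. The negative terms involving $\phi$ are $\cO(\lambda|\phi|^3+\phi^2/\lambda)$. In the first alternative they are $\cO(y^2)$ and are absorbed by $Ly^2$. In the second they are $\cO(\lambda|\kappa|^3+\kappa^2/\lambda)$. This proves \eqref{Fbound}.

\end{document}
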